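\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Rem}{Rem}
\DeclareMathOperator{\Sim}{Sim}
\DeclareMathOperator{\Hub}{Hub}
\newcommand{\Ok}{\mathcal{O}_k}
\newcommand{\PP}{\mathcal{P}}

\newcounter{claimno}
\newcommand{\claim}[1]{\par\medskip\refstepcounter{claimno}\noindent(\theclaimno)~\emph{#1}\par\medskip}

\title{Sparse containers and logarithmic treewidth:\\
stable sets in graphs without $k$ anticomplete cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is \emph{$\Ok$-free} if it does not have $k$ vertex-disjoint cycles with no edges between them. Bonamy, Bonnet, D\'epr\'es, Esperet, Geniet, Hilaire, Thomass\'e and Wesolek conjectured that for every fixed $k$, a maximum stable set of an $\Ok$-free graph can be found in polynomial time, and they gave a quasi-polynomial algorithm. We prove their conjecture, also for vertex-weighted graphs. We obtain polynomial-time algorithms for \textsc{List $3$-Coloring} and \textsc{Feedback Vertex Set} in the same classes.

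All of this follows from a container theorem. Suppose that $G$ does not have $k$ vertex-disjoint $K_{s,s}$ subgraphs with no edges between them. Then in polynomial time one can list induced subgraphs of $G$, none of which has a large complete bipartite subgraph, so that every stable set of $G$ lies in one of them. This determines exactly which hereditary classes admit polynomially many such containers. When $G$ is $\Ok$-free, the containers have logarithmic treewidth.
\end{abstract}

\section{Introduction}

Throughout, graphs are finite and have no loops or parallel edges, and logarithms are binary. Let $G$ be a graph and $X\subseteq V(G)$. We write $G[X]$ for the subgraph induced by $X$, and $G\setminus X$ for $G[V(G)\setminus X]$. We often identify $X$ with $G[X]$; for example, $\omega(X)$ is the size of a largest clique in $X$. The set of neighbors of a vertex $v$ is $N(v)$, and we put $N[v]=N(v)\cup\{v\}$ and $N[X]=\bigcup_{v\in X}N[v]$. Two sets of vertices are \emph{complete} (respectively, \emph{anticomplete}) to each other if they are disjoint and all (respectively, none) of the possible edges between them are present. We write $mH$ for the disjoint union of $m$ copies of a graph $H$. A class of graphs is \emph{hereditary} if it is closed under taking induced subgraphs. The Ramsey number $R(a,b)$ is the least $n$ such that every $n$-vertex graph has a clique of size $a$ or a stable set of size $b$.

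Many \textsf{NP}-hard problems can be solved in time $2^{O(\tau)}n^{O(1)}$ on $n$-vertex graphs of treewidth $\tau$ (see \cite{book}). Abrishami, Chudnovsky, Hajebi and Spirkl \cite{ACHS} exploited this in hereditary classes of unbounded treewidth. They proved that graphs of bounded clique number with no three-path-configuration have treewidth $O(\log n)$, and deduced polynomial-time algorithms for these graphs. Such a bound can only hold in a class that excludes large complete bipartite subgraphs. Our aim is to use logarithmic treewidth in classes where these subgraphs are allowed.

An \emph{$s$-biclique} in $G$ is the union of two sets of size $s$ that are complete to each other; the two sets need not be stable. A graph or a set of vertices is \emph{$s$-sparse} if it includes no $s$-biclique. Thus the $1$-sparse sets are the stable sets, and every induced forest is $2$-sparse. A graph is \emph{$\Ok$-free} if it does not have $k$ cycles whose vertex sets are pairwise anticomplete; equivalently, if it does not have $kK_3$ as an induced minor. Sparse $\Ok$-free graphs have logarithmic treewidth, by a theorem of Bonamy, Bonnet, D\'epr\'es, Esperet, Geniet, Hilaire, Thomass\'e and Wesolek.

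\begin{theorem}[\cite{Bonamy}]\label{logtw}
For all $k,t\geq 1$ there exists $c$ such that every $t$-sparse $\Ok$-free graph on $n\geq 2$ vertices has a feedback vertex set of size at most $c\log n$, and so has treewidth at most $c\log n+1$.
\end{theorem}

General $\Ok$-free graphs are far from sparse. They include all split graphs, all graphs with no stable set of size $k$, and all graphs with no induced $kK_2$. By combining Theorem~\ref{logtw} with branching, the authors of \cite{Bonamy} solved \textsc{Stable Set} and \textsc{$3$-Coloring} in $\Ok$-free graphs in time $n^{O_k(\log n)}$. They proposed the following.

\begin{conjecture}[\cite{Bonamy}]\label{conj}
For every $k\geq 1$, a maximum stable set of an $\Ok$-free graph can be found in polynomial time.
\end{conjecture}

This is a basic case of a question of Dallard, Milani\v{c} and \v{S}torgel \cite{DMS}, who asked whether \textsc{Stable Set} is tractable whenever a fixed planar graph is excluded as an induced minor. Bonnet and Chang \cite{BC} recently showed that the problem remains \textsf{NP}-hard for some planar graph, so the answer depends on the graph excluded. For disjoint unions of cycles, a quasi-polynomial algorithm is known when $kK_3$ together with one $4$-cycle is excluded \cite{BDGTW}, and a quasi-polynomial approximation scheme is known in general \cite{BCMPR}. We know of no earlier polynomial-time algorithm for $\Ok$-free graphs, even when $k=2$. We prove Conjecture~\ref{conj} in a stronger form.

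\begin{theorem}\label{mainalg}
For every $k\geq 1$, the problems \textsc{Maximum Weight Stable Set}, \textsc{List $3$-Coloring} and \textsc{Feedback Vertex Set} can be solved in deterministic polynomial time in $\Ok$-free graphs.
\end{theorem}

The reason behind Theorem~\ref{mainalg} has nothing to do with long cycles. Let $\pi_s(G)$ be the maximum number of pairwise anticomplete $s$-bicliques in $G$. Every $2$-biclique includes a cycle, so $\pi_2(G)<k$ for every $\Ok$-free graph $G$. We say that a family $\mathcal{F}$ of sets \emph{captures} a set $Y$ if $Y$ is a subset of a member of $\mathcal{F}$, and we refer to the members of $\mathcal{F}$ as \emph{containers}. Here is our main theorem.

\begin{theorem}\label{main}
For all $k,s\geq 1$ there exist an integer $t$ and a deterministic polynomial-time algorithm that, given a graph $G$ with $\pi_s(G)<k$, outputs a family of $t$-sparse subsets of $V(G)$ that captures every $s$-sparse subset of $V(G)$.
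\end{theorem}

In particular, the number of containers is polynomial in $|V(G)|$. If $G$ is $\Ok$-free, then each container has logarithmic treewidth by Theorem~\ref{logtw}, and we can solve our problems inside each of them. The hypothesis of Theorem~\ref{main} is also necessary, in the following sense.

\begin{theorem}\label{dichotomy}
For a hereditary class $\mathcal{G}$, the following are equivalent.
\begin{enumerate}[(i)]
\item For some $m\geq 1$, neither $mK_m$ nor $mK_{m,m}$ belongs to $\mathcal{G}$.
\item There exist $c$ and $t$ such that every $n$-vertex graph in $\mathcal{G}$ has a family of at most $cn^c$ $t$-sparse sets that captures all of its stable sets.
\end{enumerate}
\end{theorem}

The closest earlier results of this type concern other disjoint unions. Graphs with no induced $kK_2$ have polynomially many maximal stable sets \cite{BalasYu,Farber}. Brandst\"adt and Mosca \cite{BM} showed that in graphs with no induced $kK_{1,3}$, the stable sets are captured by polynomially many claw-free sets. Chudnovsky, E~S and Lokshtanov \cite{CEL} studied containers of a related kind, in quasi-polynomial number.

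\subsection{Proof outline and organization}

Our plan has some resemblance to that of \cite{ACHS}. In that paper, the troublesome vertices (``hubs'') are split into layers by repeated peeling. The layers are eliminated in turn by passing to induced subgraphs, each step has an additive cost, and the logarithmic treewidth that results is fed to dynamic programming. The peeling there relies on the graph being degenerate, which our graphs are not. We peel the unknown set $Y$ that we wish to capture, since $Y$ is sparse even when $G$ is dense. The layers of $Y$ will single out a set of hubs. Deleting the hubs decreases $\pi_s$, and accounting for the hubs that lie in $Y$ adds a constant to the clique number of the container. Unlike in \cite{ACHS}, the number of layers is bounded.

As in the branching algorithm of \cite{Bonamy}, we work with maximum collections of anticomplete bicliques, which we call packings. Deleting the closed neighborhood of a packing leaves a sparse set, its remainder. Branching on vertices that have neighbors in many packings, in the manner of \cite{Bonamy,GL}, requires logarithmically many guesses. We can afford only a constant number.

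So we consider a game in which one player picks a vertex of $Y$ and the other picks a packing, and the first player wins if the vertex lies in the closed neighborhood of the packing. If the clique number is bounded, then so is the VC-dimension, and both players have nearly optimal strategies with bounded support. This proves Theorem~\ref{main} in that case. Linear programming duality and VC-dimension were combined in a similar way by Bousquet, Lagoutte and Thomass\'e \cite{BLT} to separate cliques from stable sets.

In general the VC-dimension is unbounded, as split graphs show. However, up to a constant factor, the value of the game is always achieved by a part of $Y$ that lies in two remainders and one more vertex. We peel off a bounded number of such layers, and let $\gamma$ be the value of what is left. Since the layers have bounded clique number, a bounded amount of information lets us replace them by known sets that have sparse adjacency to $Y$. A hub is a vertex whose neighborhood is heavy in many of these sets. Every packing contains a hub, and $Y$ contains at most $\gamma^{-O(1)}$ hubs. Finally, a suitable random remainder misses each unpeeled vertex of $Y$ with probability at most $\gamma$. So a bounded number of remainders and single vertices cover all the hubs in $Y$, however small $\gamma$ may be.

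Section~\ref{sec:packings} introduces the game, and Section~\ref{sec:fingerprints} deals with bounded clique number. Section~\ref{sec:hubs} constructs the layers and hubs. Theorems~\ref{main} and~\ref{dichotomy} are proved in Section~\ref{sec:together}, and Theorem~\ref{mainalg} in Section~\ref{sec:alg}.

\section{Packings and fractional domination}\label{sec:packings}

From now until the proof of Theorem~\ref{main} is complete, we fix $s\geq 1$ and write $\pi$ for $\pi_s$. All constants may depend on $s$. Note that an $s$-sparse set has clique number less than $2s$, and that adding at most $z$ vertices to an $s$-sparse set gives an $(s+z)$-sparse set.

In this section, $G$ is a graph with $\pi(G)\geq 1$. A \emph{packing} of $G$ is the union of $\pi(G)$ pairwise anticomplete $s$-bicliques, and $\PP(G)$ denotes the set of all packings. Each packing has $2s\pi(G)$ vertices. The \emph{remainder} of a packing $P$ is $\Rem(P)=V(G)\setminus N[P]$. A subset of $V(G)$ is \emph{$\ell$-simple} if it is the union of at most $\ell$ sets, each of which is a remainder or a single vertex.

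\begin{lemma}\label{basic}
Every remainder is $s$-sparse, and every $\ell$-simple set has clique number at most $2s\ell$. If $X\subseteq V(G)$ meets every packing of $G$, then $\pi(G\setminus X)<\pi(G)$.
\end{lemma}

\begin{proof}
An $s$-biclique in $\Rem(P)$ would be anticomplete to $P$, contrary to the definition of $\pi(G)$. The bound on the clique number follows, since $\omega$ is subadditive under unions. If $\pi(G\setminus X)=\pi(G)$, then a packing of $G\setminus X$ is a packing of $G$ disjoint from $X$.
\end{proof}

For non-empty $U\subseteq V(G)$, the \emph{value} of $U$ is
\[
\val(U)=\max_{\nu}\ \min_{P\in\PP(G)}\nu(N[P]),
\]
where $\nu$ ranges over the probability distributions on $V(G)$ with support in $U$. We call $\nu$ \emph{optimal for $U$} if it attains the maximum. We put $\val(\emptyset)=0$. Clearly $0\leq\val(U)\leq 1$, and $\val(U')\leq\val(U)$ whenever $U'\subseteq U$. The minimax theorem for finite zero-sum games gives the following, which is trivial for $U=\emptyset$.

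\begin{lemma}\label{minimax}
For every $U\subseteq V(G)$ there is a probability distribution $\mu$ on $\PP(G)$ such that $\mu(\{P: u\in N[P]\})\leq\val(U)$ for every $u\in U$.
\end{lemma}

It follows that a set of small value is almost covered by a few remainders.

\begin{lemma}\label{cover}
Let $U\subseteq V(G)$, let $\rho$ be an assignment of non-negative weights to the vertices in $U$, and let $m\geq 1$. Then there exist packings $P_1,\dots,P_m$ such that
\[
\rho\bigl(U\setminus(\Rem(P_1)\cup\dots\cup\Rem(P_m))\bigr)\leq \val(U)^m\rho(U).
\]
\end{lemma}

\begin{proof}
Choose $P_1,\dots,P_m$ independently from the distribution of Lemma~\ref{minimax}. Each $u\in U$ belongs to all of $N[P_1],\dots,N[P_m]$ with probability at most $\val(U)^m$. Now take expectations.
\end{proof}

The next lemma will supply the layers. In it we stop just before a set becomes dominating, a device that also underlies the count of maximal stable sets in \cite{BalasYu,Farber}.

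\begin{lemma}\label{layer}
For every $U\subseteq V(G)$ there is a $3$-simple set $A$ such that $\val(U\cap A)\geq\val(U)/4$.
\end{lemma}

\begin{proof}
We may assume that $\val(U)>0$. Let $\delta=\val(U)/2$, so that $0<\delta\leq 1/2$. Choose $U'\subseteq U$ minimal with $\val(U')\geq\delta$. Then $U'\neq\emptyset$. Let $u\in U'$, and let $\nu$ be optimal for $U'$. By minimality, $\val(U'\setminus\{u\})<\delta$. Apply Lemma~\ref{cover} to $U'\setminus\{u\}$ with the weights $\nu$ and $m=2$. We obtain packings $P_1,P_2$ such that the set $A=\Rem(P_1)\cup\Rem(P_2)\cup\{u\}$ satisfies
\[
\nu(U'\setminus A)\leq\delta^2\leq\delta/2.
\]
Hence $\nu(A\cap N[P])\geq\delta/2$ for every packing $P$. The distribution $\nu$ conditioned on $A$ now shows that $\val(U\cap A)\geq\delta/2=\val(U)/4$.
\end{proof}

\section{Fingerprints in graphs of bounded clique number}\label{sec:fingerprints}

Let $\mathcal{R}$ be a family of subsets of a finite set $\Omega$. The \emph{traces} of $\mathcal{R}$ on $X\subseteq\Omega$ are the sets $R\cap X$ with $R\in\mathcal{R}$. If every subset of $X$ is a trace, then $X$ is \emph{shattered}. The \emph{VC-dimension} of $\mathcal{R}$ is the maximum size of a shattered set. We need two classical facts (see also \cite[Chapter 10]{Matousek}). The first is the Sauer--Shelah lemma: a family of VC-dimension at most $d$ has at most $(|X|+1)^d$ traces on every set $X$. The second is due to Vapnik and Chervonenkis.

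\begin{theorem}[\cite{VC}]\label{approx}
For all $d\geq 0$ and $\varepsilon>0$ there exists $m$ with the following property. Let $\mathcal{R}$ be a family of subsets of a finite set $\Omega$ with VC-dimension at most $d$, and let $\lambda$ be a probability distribution on $\Omega$. Then there exist $x_1,\dots,x_m$ in the support of $\lambda$, not necessarily distinct, such that for every $R\in\mathcal{R}$,
\[
\left|\frac{|\{i: x_i\in R\}|}{m}-\lambda(R)\right|<\varepsilon.
\]
\end{theorem}

The first step in the proof of the next lemma is a standard Ramsey argument (compare \cite{Lozin}).

\begin{lemma}\label{vcdim}
For all $k,w\geq 1$ there exists $d$ with the following property. Let $G$ be a graph with $1\leq\pi(G)<k$ and $\omega(G)\leq w$. Then both of the following have VC-dimension at most $d$:
\begin{itemize}
\item the family of subsets $N[P]$ of $V(G)$, for $P\in\PP(G)$; and
\item the family of subsets $\{P: v\in N[P]\}$ of $\PP(G)$, for $v\in V(G)$.
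\end{itemize}
\end{lemma}

\begin{proof}
Let $M=R(w+1,k)$. Choose $q$ such that, in any graph, every $M$ pairwise disjoint sets of $q$ vertices have subsets of size $s$, one in each, every two of which are complete or anticomplete. Such a $q$ exists, by applying the bipartite Ramsey theorem to each pair of sets in turn. Let $d_0=R(w+1,Ms+q)$.

\claim{\label{c:nbhd}The family $\{N[v]: v\in V(G)\}$ has VC-dimension less than $d_0$.}

Suppose not. Since $\omega(G)\leq w$, some stable set $X$ of size $Ms+q$ is shattered. Partition $X$ into sets $X_1,\dots,X_M$ of size $s$ and a set $W$ of size $q$. For each $i\in\{1,\dots,M\}$ and $x\in W$, choose a vertex $u_{i,x}$ with $N[u_{i,x}]\cap X=X_i\cup\{x\}$. These vertices are distinct. None of them is in $X$, because $X$ is stable and $|X_i\cup\{x\}|\geq 2$.

By the choice of $q$, there are sets $Q_i\subseteq\{u_{i,x}: x\in W\}$ of size $s$ such that every two of $Q_1,\dots,Q_M$ are complete or anticomplete. No $w+1$ of them are pairwise complete, so $k$ of them are pairwise anticomplete. For these $k$ indices $i$, the sets $X_i\cup Q_i$ are pairwise anticomplete $s$-bicliques, a contradiction. This proves (\ref{c:nbhd}).

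\medskip
Every packing has at most $p=2sk$ vertices. By (\ref{c:nbhd}) and the Sauer--Shelah lemma, the first family in the statement has at most $(a+1)^{d_0p}$ traces on a set of $a$ vertices. Next, given $a$ packings with union $U$, the set $N[v]\cap U$ determines which of them have $v$ in their closed neighborhood. So the second family has at most $(ap+1)^{d_0}$ traces on a set of $a$ packings. Both bounds are less than $2^a$ once $a$ exceeds a constant depending on $d_0$ and $p$. This proves Lemma~\ref{vcdim}.
\end{proof}

For $Y,Z\subseteq V(G)$, let $\Sim_G(Y,Z)$ be the set of all $v\in V(G)\setminus Z$ such that $N(v)\cap Z=N(y)\cap Z$ for some $y\in Y\setminus Z$. These are the vertices that $Z$ cannot tell apart from vertices of $Y$. In particular, $Y\setminus Z\subseteq\Sim_G(Y,Z)$. We think of the set $Z$ in the next theorem as a fingerprint of $Y$.

\begin{theorem}\label{fingerprint}
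For all $k,w\geq 1$ there exists $z=z(k,w)$ with the following property. Let $G$ be a graph with $\pi(G)<k$ and $\omega(G)\leq w$, and let $Y\subseteq V(G)$ be $s$-sparse. Then there exists $Z\subseteq V(G)$ with $|Z|\leq z$ such that $\Sim_G(Y,Z)$ is $s$-sparse.
\end{theorem}

\begin{proof}
We use induction on $k$. If $k=1$, then $G$ is $s$-sparse, and we take $z(1,w)=0$. Let $k\geq 2$. Let $p=2s(k-1)$ and $r=p(s-1)+1$. Let $d$ be as in Lemma~\ref{vcdim}, and let $m$ be given by Theorem~\ref{approx} for this $d$ and $\varepsilon=1/(4s)$. We show that
\[
z(k,w)=z(k-1,w)+rm+pm+s(rm)^s
\]
works. By induction we may assume that $\pi(G)=k-1$, so every packing has $p$ vertices.

\claim{\label{c:large}We may assume that $\val(Y\setminus S)>1/(4s)$ for every $S\subseteq Y$ with $|S|\leq rm$.}

Suppose that $\val(Y\setminus S)\leq 1/(4s)$ for such a set $S$. Let $\mu$ be given by Lemma~\ref{minimax} for $Y\setminus S$, and apply Theorem~\ref{approx} to $\mu$ and the second family of Lemma~\ref{vcdim}. We obtain packings $P_1,\dots,P_m$ such that each vertex of $Y\setminus S$ lies in $N[P_i]$ for fewer than $m/(2s)$ indices $i$. Let $Z=S\cup P_1\cup\dots\cup P_m$, so that $|Z|\leq rm+pm$.

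Suppose that $\Sim_G(Y,Z)$ includes an $s$-biclique $K$. Then $K$ is disjoint from every $P_i$, and by Lemma~\ref{basic} it is not contained in any $\Rem(P_i)$. So for every $i$, some vertex of $K$ has a neighbor in $P_i$. Since $|K|=2s$, some $v\in K$ has a neighbor in $P_i$ for at least $m/(2s)$ indices $i$. But $v$ has the same neighbors in $Z$ as some vertex of $Y\setminus Z\subseteq Y\setminus S$, a contradiction. Hence $Z$ satisfies the theorem. This proves (\ref{c:large}).

\claim{\label{c:nets}There are pairwise disjoint sets $S_1,\dots,S_r\subseteq Y$, each of size at most $m$, such that $S_i\cap N[P]\neq\emptyset$ for every $i$ and every packing $P$.}

Suppose that $S_1,\dots,S_{i-1}$ have been chosen, where $i\leq r$. By (\ref{c:large}), there is a distribution $\nu$ with support in $Y\setminus(S_1\cup\dots\cup S_{i-1})$ such that $\nu(N[P])>1/(4s)$ for every packing $P$. Apply Theorem~\ref{approx} to $\nu$ and the first family of Lemma~\ref{vcdim}, and let $S_i$ be the set of vertices obtained. This proves (\ref{c:nets}).

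\medskip
Let $S=S_1\cup\dots\cup S_r$, and let $H$ be the set of vertices outside $S$ with at least $s$ neighbors in $S$. Since $Y$ is $s$-sparse and $S\subseteq Y$, every $s$ vertices of $S$ have fewer than $s$ common neighbors in $Y$. Therefore $|H\cap Y|\leq s(rm)^s$.

If a packing $P$ is disjoint from $S$, then by (\ref{c:nets}) there are at least $r>p(s-1)$ edges between $P$ and $S$, and so $P$ meets $H$. Thus $S\cup H$ meets every packing. By Lemma~\ref{basic}, the graph $G'=G\setminus(S\cup H)$ satisfies $\pi(G')<k-1$. Let $Y'=Y\cap V(G')$. By induction there exists $Z'\subseteq V(G')$ with $|Z'|\leq z(k-1,w)$ such that $\Sim_{G'}(Y',Z')$ is $s$-sparse. Put
\[
Z=Z'\cup S\cup(H\cap Y).
\]
Then $|Z|\leq z(k,w)$. Let $v\in\Sim_G(Y,Z)$, and let $y\in Y\setminus Z$ have the same neighbors in $Z$ as $v$. Then $y\in Y'\setminus Z'$, so $y$ has fewer than $s$ neighbors in $S$. The same is therefore true of $v$, and so $v\in V(G')\setminus Z'$. It follows that $v\in\Sim_{G'}(Y',Z')$. Hence $\Sim_G(Y,Z)$ is $s$-sparse. This proves Theorem~\ref{fingerprint}.
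\end{proof}

We will apply Theorem~\ref{fingerprint} to an induced subgraph that the algorithm does not know, so we restate it in terms of sets that can be listed. Say that $D\subseteq V(G)$ is \emph{$z$-definable} if there exist $Z_0\subseteq Z\subseteq V(G)$ with $|Z|\leq z$, and a family $\mathcal{S}$ of subsets of $Z$, such that
\[
D=Z_0\cup\{v\in V(G)\setminus Z: N(v)\cap Z\in\mathcal{S}\}.
\]
An $n$-vertex graph has at most $2^{z+2^z}(n+1)^z$ such sets, and for fixed $z$ they can be listed in polynomial time.

\begin{corollary}\label{definable}
Let $k,w\geq 1$ and let $z=z(k,w)$. Let $G$ be a graph with $\pi(G)<k$, and let $Y\subseteq X\subseteq V(G)$, where $Y$ is $s$-sparse and $\omega(X)\leq w$. Then there is a $z$-definable set $D\subseteq V(G)$ with $Y\subseteq D$ such that:
\begin{enumerate}[(i)]
\item $D\cap X$ is $(s+z)$-sparse; and
\item every $2s$ distinct vertices of $D\cap X$ have at most $s+z$ common neighbors in $Y$.
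\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{fingerprint} to $G[X]$ and $Y$. We obtain $Z\subseteq X$ with $|Z|\leq z$ such that $M=\Sim_{G[X]}(Y,Z)$ is $s$-sparse. Let $D$ be defined by $Z$, $Z_0=Z\cap Y$ and $\mathcal{S}=\{N(y)\cap Z: y\in Y\setminus Z\}$. Then $Y\subseteq D$ and $D\cap X=Z_0\cup M$, which gives (i).

Among any $2s$ vertices of $D\cap X$, either $s$ lie in $Z_0$ or $s$ lie in $M$. In the first case they have fewer than $s$ common neighbors in $Y$, because $Z_0\subseteq Y$ and $Y$ is $s$-sparse. In the second case they have fewer than $s$ common neighbors in $M$, and $Y\subseteq M\cup Z$. This gives (ii).
\end{proof}

\section{Layers and hubs}\label{sec:hubs}

We now drop the bound on the clique number. Throughout this section, let $k\geq 2$, let $G$ be a graph with $\pi(G)=k-1$, and put
\[
p=2s(k-1),\qquad L=2sp+1,\qquad z=z(k,\,2s+6sL).
\]
Thus every packing of $G$ has $p$ vertices.

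A \emph{layering} of $G$ is a sequence $\mathcal{B}=(B_1,\dots,B_L)$ of pairwise disjoint subsets of $V(G)$, each with positive value. (Their union need not be $V(G)$.) An optimal distribution for $B_i$ is the solution of a linear program whose size is polynomial in $|V(G)|$. We fix a deterministic polynomial-time algorithm for linear programming, and let $\nu_i$ be the optimal distribution for $B_i$ that it returns. Let
\[
\theta=\min_{1\leq i\leq L}\val(B_i).
\]
A vertex $v$ is \emph{$i$-heavy} if $\nu_i(N[v])\geq\theta/p$. It is a \emph{hub} of $\mathcal{B}$ if it is $i$-heavy for at least $2s+1$ indices $i$. We denote the set of hubs by $\Hub(\mathcal{B})$. Given $\mathcal{B}$, this set can be computed in polynomial time.

\begin{lemma}\label{hubshit}
For every layering $\mathcal{B}$, we have $\pi(G\setminus\Hub(\mathcal{B}))<k-1$.
\end{lemma}

\begin{proof}
Let $P$ be a packing. For each $i$ we have $\sum_{v\in P}\nu_i(N[v])\geq\nu_i(N[P])\geq\theta$, so some vertex of $P$ is $i$-heavy. Since $L>2sp$, some vertex of $P$ is a hub. Now apply Lemma~\ref{basic}.
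\end{proof}

Say that a layering is \emph{admissible} if there are $3$-simple sets $A_1,\dots,A_L$ and a $z$-definable set $D$ such that for every $i$,
\[
B_i=D\cap\bigl(A_i\setminus(A_1\cup\dots\cup A_{i-1})\bigr).
\]
There are only polynomially many admissible layerings. The following is the heart of the proof.

\begin{theorem}\label{fewhubs}
There exists $\ell$, depending only on $k$ and $s$, such that for every $s$-sparse set $Y\subseteq V(G)$, one of the following holds:
\begin{enumerate}[(i)]
\item $Y$ is contained in an $\ell$-simple set; or
\item for some admissible layering $\mathcal{B}$, the set $Y\cap\Hub(\mathcal{B})$ is contained in an $\ell$-simple set.
\end{enumerate}
\end{theorem}

\begin{proof}
Let
\[
C=2^L(s+z)(4p)^{2s},\qquad m=2s+\lceil\log C\rceil+1,\qquad \ell=3L+m+4^sC.
\]
We begin by peeling $L$ layers from $Y$. Let $Y_0=Y$. For $i=1,\dots,L$ in turn, use Lemma~\ref{layer} to choose a $3$-simple set $A_i$ with
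\[
\val(Y_{i-1}\cap A_i)\geq\val(Y_{i-1})/4,
\]
and let $Y_i=Y_{i-1}\setminus A_i$. Put $A=A_1\cup\dots\cup A_L$ and $\gamma=\val(Y_L)$. Then $A$ is $3L$-simple and $Y_L=Y\setminus A$.

If $\gamma=0$, then Lemma~\ref{cover} with unit weights shows that $Y_L$ is contained in a single remainder, and (i) holds. So we may assume that $\gamma>0$.

Let $X=Y\cup A$. By Lemma~\ref{basic}, $\omega(X)\leq 2s+6sL$. Let $D$ be the $z$-definable set given by Corollary~\ref{definable} for $X$ and $Y$. For $1\leq i\leq L$ let $B_i=D\cap(A_i\setminus(A_1\cup\dots\cup A_{i-1}))$, and let $\mathcal{B}=(B_1,\dots,B_L)$.

\claim{\label{c:theta}$\mathcal{B}$ is an admissible layering, and $\theta\geq\gamma/4$.}

The sets $B_i$ are pairwise disjoint. Since $Y\subseteq D$, we have $Y_{i-1}\cap A_i\subseteq B_i$. Since $Y_L\subseteq Y_{i-1}$, it follows that
\[
\val(B_i)\geq\val(Y_{i-1}\cap A_i)\geq\val(Y_{i-1})/4\geq\gamma/4>0.
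\]
This proves (\ref{c:theta}).

\medskip
Let $U=Y_L\cap\Hub(\mathcal{B})$.

\claim{\label{c:count}$|U|\leq C\gamma^{-2s}$.}

Fix $J\subseteq\{1,\dots,L\}$ with $|J|=2s$, and let $U_J$ be the set of vertices in $U$ that are $i$-heavy for every $i\in J$. For each $i\in J$, choose $q_i$ at random according to $\nu_i$, independently. The vertices $q_i$ are distinct, because the sets $B_i$ are disjoint, and they belong to $D\cap X$. By Corollary~\ref{definable}(ii), they always have at most $s+z$ common neighbors in $Y$.

On the other hand, let $v\in U_J$. Then $v\notin A$, so $\nu_i(N(v))=\nu_i(N[v])\geq\theta/p$ for all $i\in J$. Hence $v$ is adjacent to all the vertices $q_i$ with probability at least $(\theta/p)^{2s}$. Taking expectations and using (\ref{c:theta}), we get
\[
|U_J|\leq(s+z)(p/\theta)^{2s}\leq(s+z)(4p/\gamma)^{2s}.
\]
Every vertex of $U$ lies in some $U_J$, and there are at most $2^L$ choices for $J$. This proves (\ref{c:count}).

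\claim{\label{c:covered}$U$ is contained in an $(m+4^sC)$-simple set.}

If $\gamma>1/2$, then $|U|\leq 4^sC$ by (\ref{c:count}), and we use single vertices. Suppose that $\gamma\leq 1/2$. Since $U\subseteq Y_L$, we have $\val(U)\leq\gamma$. By Lemma~\ref{cover} with unit weights, there are $m$ remainders such that the number of vertices of $U$ in none of them is at most
\[
\gamma^m|U|\leq C\gamma^{m-2s}\leq C\,2^{-(m-2s)}\leq 1/2.
\]
So these remainders cover $U$. This proves (\ref{c:covered}).

\medskip
Finally, $Y\cap\Hub(\mathcal{B})\subseteq A\cup U$, and $A$ is $3L$-simple. By (\ref{c:covered}), outcome (ii) holds. This proves Theorem~\ref{fewhubs}.
\end{proof}

\section{Putting the pieces together}\label{sec:together}

We first construct containers of bounded clique number, and then make them sparse.

\begin{theorem}\label{smallomega}
For every $k\geq 1$ there exist $w_k\geq 1$ and a deterministic polynomial-time algorithm that, given a graph $G$ with $\pi(G)<k$, outputs a family $\mathcal{F}_k(G)$ of subsets of $V(G)$, each with clique number at most $w_k$, that captures every $s$-sparse subset of $V(G)$.
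\end{theorem}

\begin{proof}
We use induction on $k$. For $k=1$ we output $\{V(G)\}$ and take $w_1=2s$.

Let $k\geq 2$, let $\ell$ be as in Theorem~\ref{fewhubs}, and put $w_k=w_{k-1}+2s\ell$. By examining all sets of $2s(k-1)$ vertices, we decide whether $\pi(G)=k-1$. If not, we output $\mathcal{F}_{k-1}(G)$. Otherwise we have found $\PP(G)$, and so we can list all $\ell$-simple sets and all admissible layerings in polynomial time. The family $\mathcal{F}_k(G)$ consists of:
\begin{itemize}
\item all $\ell$-simple sets; and
\item all sets $X\cup X'$, where $X$ is $\ell$-simple and $X'\in\mathcal{F}_{k-1}(G\setminus\Hub(\mathcal{B}))$ for some admissible layering $\mathcal{B}$.
\end{itemize}
The recursive calls are valid by Lemma~\ref{hubshit}. There are polynomially many of them, and each takes polynomial time by induction. By Lemma~\ref{basic}, every member of $\mathcal{F}_k(G)$ has clique number at most $w_k$.

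Let $Y\subseteq V(G)$ be $s$-sparse. If Theorem~\ref{fewhubs}(i) holds, then a set of the first kind includes $Y$. Otherwise there are an admissible layering $\mathcal{B}$ and an $\ell$-simple set $X$ with $Y\cap\Hub(\mathcal{B})\subseteq X$. The set $Y\setminus\Hub(\mathcal{B})$ is $s$-sparse, so by induction it lies in some $X'\in\mathcal{F}_{k-1}(G\setminus\Hub(\mathcal{B}))$. Then $Y\subseteq X\cup X'$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $z=z(k,w_k)$ and $t=s+z$. Compute $\mathcal{F}_k(G)$. For each $X\in\mathcal{F}_k(G)$ and each $z$-definable set $D$, test by brute force whether $D\cap X$ is $t$-sparse, and output it if so. This takes polynomial time.

Let $Y$ be $s$-sparse. By Theorem~\ref{smallomega}, $Y\subseteq X$ for some $X\in\mathcal{F}_k(G)$, and $\omega(X)\leq w_k$. By Corollary~\ref{definable}, there is a $z$-definable set $D$ such that $D\cap X$ includes $Y$ and is $t$-sparse. So the output captures $Y$.
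\end{proof}

\begin{proof}[Proof of Theorem~\ref{dichotomy}]
Suppose that (i) holds, and let $s=R(m,m)$. Every $s$-biclique includes an induced $K_m$ or an induced $K_{m,m}$. So a graph with $2m$ pairwise anticomplete $s$-bicliques has $mK_m$ or $mK_{m,m}$ as an induced subgraph. Hence $\pi_s(G)<2m$ for all $G\in\mathcal{G}$. Since stable sets are $s$-sparse, (ii) follows from Theorem~\ref{main}.

Now suppose that (i) fails, and fix $t$. Since $\mathcal{G}$ is hereditary, for every $m$ it contains a graph $G$ isomorphic to $mK_{2t}$ or to $mK_{t,t}$. Choose a stable set of $G$ by taking one vertex from each component, uniformly and independently. Each component is a $t$-biclique, so a $t$-sparse set omits a vertex of each component. It therefore includes our random stable set with probability at most $(1-1/(2t))^m$. Thus at least $(1-1/(2t))^{-m}$ containers are needed. Since $|V(G)|=2tm$ and $m$ is arbitrary, (ii) fails.
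\end{proof}

\section{Algorithmic consequences}\label{sec:alg}

Given an $n$-vertex graph of treewidth $\tau$, one can compute a tree decomposition of width $O(\tau)$ in time $2^{O(\tau)}n^{O(1)}$ \cite{RS,book}. On such a decomposition, \textsc{Maximum Weight Stable Set} and \textsc{List $3$-Coloring} can be solved in time $2^{O(\tau)}n^{O(1)}$ by standard dynamic programming \cite{book}, and so can \textsc{Feedback Vertex Set} \cite{BCKN}. All of these algorithms are deterministic. As observed in \cite[Section 9]{ACHS}, such running times are polynomial when $\tau=O(\log n)$. Theorem~\ref{main} extends this observation to classes in which only the sparse members have logarithmic treewidth.

\begin{theorem}\label{transfer}
Let $k\geq 1$ and $s\geq 2$, and let $\mathcal{G}$ be a hereditary class such that:
\begin{itemize}
\item $\pi_s(G)<k$ for every $G\in\mathcal{G}$; and
\item for every $t$, the $t$-sparse $n$-vertex graphs in $\mathcal{G}$ have treewidth $O_t(\log n)$.
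\end{itemize}
Then \textsc{Maximum Weight Stable Set}, \textsc{List $3$-Coloring} and \textsc{Feedback Vertex Set} can be solved in deterministic polynomial time in $\mathcal{G}$.
\end{theorem}

\begin{proof}
Let $G\in\mathcal{G}$ have $n$ vertices. Let $t$ be as in Theorem~\ref{main}, and compute the family $\mathcal{F}$ given by that theorem. Since $s\geq 2$, it captures every stable set and every induced forest of $G$. For each $X\in\mathcal{F}$, the graph $G[X]$ is a $t$-sparse member of $\mathcal{G}$, so it has treewidth $O(\log n)$.

We can therefore find, in polynomial time, a maximum weight stable set and a largest induced forest of $G[X]$ for every $X\in\mathcal{F}$. The best of these stable sets is optimal for $G$. The complement of the largest of these forests is a minimum feedback vertex set of $G$.

Now suppose that each vertex of $G$ has a list, which is a subset of $\{1,2,3\}$. We try every triple $(X_1,X_2,X_3)$ of members of $\mathcal{F}$. For each color $a$, remove $a$ from the lists of all vertices outside $X_a$. Color classes are stable, so the original instance has a solution if and only if one of these restricted instances does.

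In a restricted instance, as long as some vertex has a list $\{a\}$ of size one, give it color $a$, delete it, and remove $a$ from the lists of its neighbors. Reject the triple if any list is or becomes empty. Let $G'$ be the induced subgraph that remains. Every list in $G'$ has size at least two.

We claim that $G'$ is $3t$-sparse. Suppose that it has a $3t$-biclique. There are only three pairs of colors, so on each side there are $t$ vertices whose lists include the same pair. The two pairs share a color $a$. Then $X_a$ includes a $t$-biclique, a contradiction. Hence $G'$ has treewidth $O(\log n)$, and the restricted instance can be solved in polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainalg}]
The class of $\Ok$-free graphs is hereditary, and its members satisfy $\pi_2(G)<k$. By Theorem~\ref{logtw}, we may apply Theorem~\ref{transfer} with $s=2$.
\end{proof}

The exponent in our running time is very large, because of the Ramsey argument in Lemma~\ref{vcdim} and the two inductions on $k$. Some dependence on $k$ is to be expected. A graph whose vertex set is the union of $k$ cliques is $\mathcal{O}_{k+1}$-free, and deciding whether it has a stable set of size $k$ is \textsf{W[1]}-hard with parameter $k$ \cite{book}. So the exponent cannot be made independent of $k$ unless $\textsf{FPT}=\textsf{W[1]}$.

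Our method does not cover graphs without $k$ pairwise anticomplete \emph{long} induced cycles. These include $mK_m$ for every $m$, so by Theorem~\ref{dichotomy} a polynomial-time algorithm for them would need containers that are not sparse.

\end{document}
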